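\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The free boundary of a degenerate obstacle problem]{Regularity of the free boundary of a degenerate obstacle problem with generalized Orlicz growth}
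\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Caffarelli's theorem on the obstacle problem to the degenerate equation $\Delta_pu=\chi_{\{u>0\}}$ in every dimension $n$, for a range of exponents $2<p\le p_n$. Global solutions are convex, and at each free boundary point either the free boundary is $C^{1,\alpha}$ or the contact set has density zero. For every $p>2$ this alternative holds outside a closed set of dimension less than $n-1$. The free boundary results cover generalized Orlicz functions that behave like a power at the origin, such as variable exponent and double phase functions.
\end{abstract}

\maketitle

\section{Introduction}

When a load presses a membrane against a flat obstacle, there are two unknowns: the shape of the membrane and the region in which it touches the obstacle. For an inhomogeneous nonlinear material, both are determined by the problem
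\begin{equation}\label{eq:min}
\min_u\bigg\{\int_\Omega \phi(x,|\nabla u|)+f(x)u\,dx \,:\, u\ge0 \text{ in }\Omega,\ u|_{\partial\Omega}=g\bigg\},
\end{equation}
where $f>0$ is the load. The basic example is $\phi(x,t)=t^p/p$ with $f=1$. It leads to the \emph{$p$-obstacle problem}
\begin{equation}\label{eq:pobs}
\Delta_pu:=\Div(|\nabla u|^{p-2}\nabla u)=\chi_{\{u>0\}},\qquad u\ge0 .
\end{equation}

H\"older continuity of the gradient is known for very general energies. It was proved by Lieberman \cite{Lie91} for Orlicz growth and by H\"ast\"o and Ok \cite{HasO22} for generalized Orlicz growth. Karppinen and Lee \cite{KarL20}, whose work is our starting point, carried the latter result over to obstacle problems. This paper is concerned with the second unknown, the free boundary $\Gamma=\Omega\cap\partial\{u>0\}$.

For the Laplacian, the central result on $\Gamma$ is Caffarelli's dichotomy \cite{Caf77,Caf98}: at every free boundary point, either $\Gamma$ is a smooth hypersurface nearby, or the contact set $\{u=0\}$ is asymptotically contained in a hyperplane. Its proof rests on the convexity of global solutions, which in turn uses that the second derivatives of $u$ are harmonic in $\{u>0\}$.

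When $p\ne2$, the operator in \eqref{eq:pobs} loses uniform ellipticity at every free boundary point, and this argument for convexity is not available. The free boundary is known to be porous \cite{KKPS00} and to have locally finite $(n-1)$-dimensional measure \cite{LeeS03}. For extensions to Orlicz growth, variable exponents and lower order terms, see \cite{ChaL11,ChaLR12,YuZ26}. Andersson \cite{And16} developed an improvement of flatness for $p>2$ and applied it at almost every point where the contact set has a measure theoretic normal. To our knowledge, neither convexity nor the dichotomy has been proved for any $p\neq2$ in any dimension $n\ge3$.

Two examples show that these properties are not stable under perturbation. For the $p$-Laplacian with the obstacle $-|x|^2$ and no load, the free boundary can have a corner whenever $p\ne2$ \cite{FKR17}. For the Alt--Phillips problem with $n\ge4$, there are singular minimizing cones whose contact set has positive density, for exponents arbitrarily close to that of the obstacle problem \cite{SavY25}.

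Our first main result, Theorem~\ref{thm:fb}, is Caffarelli's dichotomy for \eqref{eq:min} in every dimension. It holds at each point where the exponent of $\phi$ at $t=0$ lies in $[2,p_n]$, where $p_n>2$ depends only on $n$. For larger exponents it holds outside a closed set of dimension less than $n-1$. The second, Theorem~\ref{thm:convex}, is the convexity of global solutions of \eqref{eq:pobs} for $2<p\le p_n$. The number $p_n$ comes from a compactness argument, and we do not know whether the exceptional set can be non-empty when $p>p_n$.

Both results follow from Theorem~\ref{thm:decay}, which holds for all $p>2$: if a solution is close to convex at one scale, then its rescalings at a contact point approach convexity at a power rate. The source of this decay is that solutions scale like $r^{p/(p-1)}$, which is subquadratic. A lower bound for the Hessian therefore improves on passing to a smaller scale. This principle is familiar from thin and nonlocal obstacle problems, see for instance \cite{CRS17}. As $p\downarrow2$, however, the gain per scale is only of order $p-2$. The error caused by the nonlinearity has the same order, and it is singular where the gradient vanishes. The point of Theorem~\ref{thm:decay} is that its smallness threshold does not degenerate as $p\downarrow2$.

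To prove it, we regularize the operator at a gradient level proportional to the current lack of convexity. This changes the solution by much less than the gain. We then estimate the regularized solution by a three-point maximum principle. Here we combine the concavity function of Korevaar \cite{Kor83} (see also \cite{ALL97}) with a penalization in the spirit of Ishii and Lions \cite{IshL90}, and we absorb the singular error terms by a sup-convolution. The passage from convexity to regularity follows Caffarelli's scheme, with an improvement of flatness modelled on De Silva and Savin \cite{DeSS21}.

\section{Preliminaries and main results}

Throughout, $\Omega\subset\Rn$ is a bounded domain, $n\ge2$, and $B_r=B_r(0)$. We fix $\bar p\ge3$, consider exponents $p\in[2,\bar p]$, and write $p'=p/(p-1)\in(1,2]$. A constant is \emph{universal} if it depends only on $n$ and $\bar p$. Unless stated otherwise, $c$ and $C$ are positive universal constants. Matrices carry the Hilbert--Schmidt norm.

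\subsection*{Growth conditions}
Let $\phi:\Omega\times[0,\infty)\to[0,\infty)$ be measurable in $x$, and convex and $C^1$ in $t$, with $\phi(x,0)=0$ and with $\phi'=\partial_t\phi$ locally bounded. Since $\nabla u$ vanishes on $\Gamma$, only small values of $t$ matter. We assume that there are $\beta\in(0,1)$, $L\ge1$ and functions $p,a,f\in C^{0,\beta}(\Omega)$ with $2\le p\le\bar p$ and $1/L\le a,f\le L$ such that
\begin{equation}\label{eq:P}
|\phi'(x,t)-a(x)t^{p(x)-1}|\le Lt^{p(x)-1+\beta}\qquad\text{for }x\in\Omega,\ 0\le t\le1 .
\end{equation}
Examples are $t^{p(x)}$, $t^{p(x)}\log(e+t)$, and $t^p+b(x)t^q$ with $q>p$ and bounded $b\ge0$. We write $\partial\phi(x,\xi)=\phi'(x,|\xi|)\xi/|\xi|$.

\begin{defn}
A non-negative function $u\in C^{1,\beta}_{\rm loc}(\Omega)$ is a \emph{solution to the $(\phi,f)$-obstacle problem} if
\begin{equation}\label{eq:VI}
\int_\Omega\partial\phi(x,\nabla u)\cdot\nabla\eta+f\eta\,dx\ge0
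\end{equation}
for all compactly supported $\eta\in W^{1,1}(\Omega)$ with $\eta\ge-u$.
\end{defn}

Thus we take H\"older continuity of the gradient as given; the exponent $\beta$ may be as small as we like. Minimizers of \eqref{eq:min} have this regularity, for example, in the standard, Orlicz and variable exponent cases \cite{Fan07,Lie91}. Testing \eqref{eq:VI} with smooth $\eta\ge0$ and with small multiples of $-\eta\min\{u/s,1\}$, and letting $s\to0$, we get
\begin{equation}\label{eq:LS}
f\chi_{\{u>0\}}\le\Div\partial\phi(x,\nabla u)\le f .
\end{equation}

A point $x_0\in\Gamma$ is \emph{regular} if, near $x_0$ and in suitable coordinates, $\{u>0\}$ is the region above the graph of a $C^{1,\alpha}$-function for some $\alpha>0$. It is \emph{thin} if
\[
\min_{|\nu|=1}\ \sup\big\{|(x-x_0)\cdot\nu| : x\in B_r(x_0),\ u(x)=0\big\}=o(r)\qquad\text{as }r\to0 .
\]
The contact set has density $\frac12$ at regular points and density $0$ at thin points.

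\subsection*{The $p$-obstacle problem}
A \emph{$p$-solution} is a non-negative $C^1$-function with $\chi_{\{u>0\}}\le\Delta_pu\le1$ in the weak sense. These are the local minimizers of \eqref{eq:min} for $\phi=t^p/p$ and $f=1$, that is, the solutions of \eqref{eq:pobs}. A $p$-solution is \emph{global} if it is defined in $\Rn$ and vanishes somewhere. The class of $p$-solutions is invariant under the rescalings
\[
u_{x_0,r}(x)=r^{-p'}u(x_0+rx),\qquad u_r=u_{0,r}.
\]
The \emph{half-space solutions} are $U^\nu(x)=(x\cdot\nu)_+^{p'}/p'$ with $|\nu|=1$.

A function $w$ is \emph{$(m,\e)$-convex} in a ball $B$ if
\[
w(\lambda x+(1-\lambda)y)\le\lambda w(x)+(1-\lambda)w(y)+m\lambda(1-\lambda)|x-y|^2+\e
\]
for all $x,y\in\overline B$ and $\lambda\in[0,1]$. For $\e=0$ this says that $w+m|x|^2$ is convex. The \emph{convexity defect} $\D(w)$ is the least $\e\ge0$ for which $w$ is $(0,\e)$-convex in $B_1$.

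\subsection*{Main results}
The number $p_n>2$ in the first two theorems depends only on $n$.

\begin{thm}\label{thm:fb}
Assume \eqref{eq:P} and let $u$ be a solution to the $(\phi,f)$-obstacle problem. There is a relatively closed set $\Sigma\subset\Gamma$ such that every point of $\Gamma\setminus\Sigma$ is either regular or thin, and the following hold.
\begin{itemize}
\item[(i)] $\Sigma$ contains no point $x$ with $p(x)\le p_n$. In particular, $\Sigma$ is empty if $2\le p(x)\le p_n$ in $\Omega$.
\item[(ii)] The Hausdorff dimension of $\Sigma$ is at most $s_0$, where $s_0<n-1$ is universal.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:convex}
If $2\le p\le p_n$, then every global $p$-solution in $\Rn$ is convex.
\end{thm}

The case $p=2$ is Caffarelli's theorem \cite{Caf98}, which we use. The next estimate is the core of the paper.

\begin{thm}\label{thm:decay}
There are universal constants $\e_0,C>0$ with the following property. If $2<p\le\bar p$ and $u$ is a $p$-solution in $B_8$ with $u(0)=0$ and $\D(u)\le\e_0$, then
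\[
\D(u_r)\le C\,r^{(2-p')/2}\,\D(u)\qquad\text{for all }r\in(0,1].
\]
\end{thm}

\subsection*{Estimates for $p$-solutions}
We use two classical results, whose constants are uniform for $p\in[2,\bar p]$. The first consists of the Harnack, H\"older and Caccioppoli estimates for equations of $p$-Laplace type with bounded data \cite{Tru67}. The second is the interior $C^{1,\alpha}$-estimate for bounded solutions of $\Div(g(|\nabla w|)\nabla w/|\nabla w|)\in L^\infty$, where $1\le tg'(t)/g(t)\le C$ and $c\le g(1)\le C$ \cite{Lie91}. They give part (1) of the following standard lemma. Part (2) follows by testing with $(u_1-u_2)_+$, and part (3) by comparison with $c|x-x_0|^{p'}$; see also \cite{KKPS00}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item A $p$-solution in $B_{2r}$ satisfies $\sup_{B_r}u\le C(u(0)+r^{p'})$. Locally bounded families of $p$-solutions with $p\in[2,\bar p]$ are precompact in $C^1_{\rm loc}$, and their limits are solutions for the limit exponent.
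\item Let $u_1,u_2\ge0$ in a bounded open set, with $\Delta_pu_1\ge1$ in $\{u_1>0\}$ and $\Delta_pu_2\le1$. If $u_1\le u_2$ on the boundary, then $u_1\le u_2$.
\item If $u$ is a $p$-solution in $B_r(x_0)$ and $x_0\in\overline{\{u>0\}}$, then $\sup_{B_r(x_0)}u\ge cr^{p'}$.
\end{enumerate}
\end{lem}

We also need two consequences of the differentiated equation. Estimates of this kind appear in \cite{LeeS03} and \cite{DamS04}. We include the proof to show that the constants are uniform in $p$.

\begin{lem}\label{lem:second}
Let $u$ be a $p$-solution in $B_8$ with $u(0)=0$. Set $O=\{\nabla u\ne0\}$ and $\nu=\nabla u/|\nabla u|$ in $O$. Then, for every $\kappa>0$,
\[
\big|B_2\cap\{0<|\nabla u|<\kappa\}\big|\le C\kappa
\qquad\text{and}\qquad
\int_{B_2\cap O}|\nabla u|^{p-1}|D\nu|^2\,dx\le C .
\]
\end{lem}

\begin{proof}
We have $|\nabla u|\le C$ in $B_3$. In $O$ the function $u$ is positive and smooth, and $\Div(M\nabla\partial_iu)=0$, where $M=|\nabla u|^{p-2}(I+(p-2)\nu\otimes\nu)$. We may test this equation with $\eta^2T(\partial_iu)$ if $\eta$ is a cut-off function and $T$ is Lipschitz and vanishes near $0$. Taking $T(t)=\sgn(t)(|t|-s)_+$ and letting $s\to0$, we get $\int_{B_{5/2}\cap O}|\nabla u|^{p-2}|D^2u|^2\,dx\le C$. Hence
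\begin{equation}\label{eq:L1}
\int_{B_{5/2}\cap O}|\nabla u|^{p-2}|D^2u|\,dx\le C .
\end{equation}
Let $E=B_2\cap\{0<|\nabla u|<\kappa\}$. The choice $T(t)=\sgn(t)(\min\{|t|,\kappa\}-s)_+$ and \eqref{eq:L1} give $\int_E|\nabla u|^{p-2}|D^2u|^2\,dx\le C\kappa$. In $E$ we have $1=(\Delta_pu)^2\le C|\nabla u|^{p-2}|D^2u|^2$, so the first claim follows.

Next, in $O$ we have
\[
\Div(M\nabla|\nabla u|)=|\nabla u|\sum_kM\nabla\nu_k\cdot\nabla\nu_k\ge|\nabla u|^{p-1}|D\nu|^2 .
\]
We test with $\eta^2T(|\nabla u|)$, where $0\le T\le1$ is non-decreasing and vanishes near $0$. Using \eqref{eq:L1} and letting $T\uparrow1$, we get the second claim.
\end{proof}

\section{Convexity of global solutions}

In this section $2<p\le\bar p$ and $\gamma=p-2$, and $u$ is a $p$-solution in $B_8$ with $u(0)=0$. Universal constants stay bounded as $\gamma\to0$, so all factors of $\gamma$ that matter are displayed.

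\subsection{Comparison functions}
Fix a smooth non-decreasing function $\rho_1$ on $[0,\infty)$ with $\rho_1(t)\ge t$, $\rho_1(t)=1$ for $t\le\frac12$ and $\rho_1(t)=t$ for $t\ge2$. For $\kappa\in(0,1]$ and $\xi\in\Rn$ we set
\[
\rho(\xi)=\kappa\rho_1(|\xi|/\kappa),\quad
\sigma(\xi)=\rho(\xi)^\gamma\xi,\quad
A(\xi)=I+\gamma\,\frac{\xi\otimes\nabla\rho(\xi)}{\rho(\xi)},\quad
b(\xi)=\rho(\xi)^{-\gamma}.
\]
Then $\rho\ge\kappa$, and $\rho(\xi)$ is comparable to $\kappa+|\xi|$. In particular, $\rho(\xi)$ and $\rho(\xi')$ are comparable if $|\xi-\xi'|\le\kappa$. The matrix $A$ is symmetric, $I\le A\le CI$, and $D\sigma=\rho^\gamma A$. With $S=A^{1/2}$ we have
\begin{equation}\label{eq:symbols}
|D^jA|+|D^jS|+b^{-1}|D^jb|\le C\gamma\rho^{-j},\qquad j=1,2 .
\end{equation}

Let $\tau=\gamma\kappa^{1+\frac1{2n}}$. Choose a smooth non-decreasing function $h$ with $h=0$ on $(-\infty,0]$ and $h=1$ on $[\tau,\infty)$. Our comparison function $w$ is the solution of
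\begin{equation}\label{eq:w}
\Div\sigma(\nabla w)=h(w)\ \text{ in }B_2,\qquad w=u\ \text{ on }\partial B_2,
\end{equation}
obtained by minimizing a convex functional. By the maximum principle, $0\le w\le C$. By \cite{Lie91}, $\|w\|_{C^{1,\alpha}(\overline B_1)}\le C$ with universal $\alpha$ and $C$. The equation is non-degenerate, so $w$ is smooth, and
\begin{equation}\label{eq:nondiv}
\tr\big(A(\nabla w)D^2w\big)\le b(\nabla w),\qquad\text{with equality where }w>\tau .
\end{equation}

\begin{lem}\label{lem:reg}
We have $|u-w|\le C\tau$ in $B_2$.
\end{lem}

\begin{proof}
Let $E=B_2\cap\{0<|\nabla u|<2\kappa\}$, so that $|E|\le C\kappa$ by Lemma~\ref{lem:second}. For $0<t\le\rho$ we have $t(\rho^\gamma-t^\gamma)\le\gamma\rho^\gamma t\log(\rho/t)\le\gamma\rho^{1+\gamma}$. Therefore
\[
\big|\sigma(\nabla u)-|\nabla u|^\gamma\nabla u\big|\le C\gamma\kappa^{1+\gamma}\chi_E\qquad\text{in }B_2 .
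\]
For $t\ge\tau$, let $\zeta=\sgn(u-w)(|u-w|-t)_+$ and $F_t=\{|u-w|>t\}$. Where $\zeta>0$ we have $\Delta_pu=1$, and where $\zeta<0$ we have $h(w)=1$. Thus $(\Delta_pu-h(w))\zeta\ge0$. We test both equations with $\zeta$ and use $D\sigma\ge\kappa^\gamma I$ to obtain
\[
\kappa^\gamma\int_{B_2}|\nabla\zeta|^2\,dx\le\int_{B_2}\big(\sigma(\nabla u)-\sigma(\nabla w)\big)\cdot\nabla\zeta\,dx\le C\gamma\kappa^{1+\gamma}\int_E|\nabla\zeta|\,dx .
\]
Hence $\|\nabla\zeta\|_{L^2}\le C\gamma\kappa|E\cap F_t|^{1/2}$. By the inequalities of H\"older and Sobolev,
\[
y(t):=\|\zeta\|_{L^1}\le C|F_t|^{\frac1n+\frac12}\|\nabla\zeta\|_{L^2}\le C\gamma\kappa|E|^{\frac1{2n}}|F_t|^{1+\frac1{2n}}\le C\tau|F_t|^{1+\frac1{2n}} .
\]
Since $y'(t)=-|F_t|$ almost everywhere and $y(\tau)\le C\tau$, integration shows that $y(t)=0$ for $t\ge C\tau$.
\end{proof}

\subsection{A three-point estimate}
Suppose that $w$ is $(m,\e)$-convex in $B_1$, with $m,\e>0$. For a constant $K\ge1$ to be chosen, we set
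\[
m'=m+20\e,\qquad k=K\e,\qquad \ell=m'+k .
\]
For $z\in\overline B_{1/2}$ we define
\begin{equation}\label{eq:env}
\bar w(z)=\min\Big\{\lambda w(x)+(1-\lambda)w(y)+\lambda(1-\lambda)\big(m'|x-y|^2+k|x-y|\big)\Big\}.
\end{equation}
The minimum is over all $\lambda\in[0,1]$ and all $x,y$ with $|x-y|\le\frac12$ and $\lambda x+(1-\lambda)y=z$. The function $\bar w$ is continuous and non-negative, and $0\le w-\bar w\le\e$. The term $k|x-y|$ makes $\bar w$ a strict supersolution, up to an error, wherever $\bar w<w$.

\begin{lem}\label{lem:three}
There is a universal $c_1\in(0,1)$ such that the following holds if $\ell\le c_1\kappa$. Let $z\in B_{1/2}$ with $\bar w(z)<w(z)$, and let $W$ be a $C^2$-function such that $W-\bar w$ has a local maximum at $z$. Then $\xi=\nabla W(z)$ and $Z=D^2W(z)$ satisfy
\[
\tr\big(A(\xi)Z\big)\le b(\xi)-K\e+C\,\frac{\gamma\ell^2}{\rho(\xi)^2}\,\big(|Z|+b(\xi)+1\big).
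\]
The constants $c_1$ and $C$ do not depend on $K$.
\end{lem}

\begin{proof}
Let $(x,y,\lambda)$ realize $\bar w(z)$. Since $\bar w(z)<w(z)$, we have $0<\lambda<1$ and $d:=|x-y|>0$. Put $e=(x-y)/d$, $\tilde w=w+m'|\cdot|^2$ and $\tilde W=W+m'|\cdot|^2$. The expression minimized in \eqref{eq:env} equals
\[
\lambda\tilde w(x)+(1-\lambda)\tilde w(y)-m'|z|^2+k\lambda(1-\lambda)d .
\]

We first show that $d<\frac12$. By symmetry we may assume that $\lambda\le\frac12$. The triple $(\frac{x+y}2,y,2\lambda)$ is admissible for $z$, so by minimality and $(m,\e)$-convexity,
\[
0\ge\lambda\big[\tilde w(x)+\tilde w(y)-2\tilde w(\tfrac{x+y}2)\big]+k\lambda^2d\ge\lambda(10\e d^2-2\e).
\]
Thus $d^2\le\frac15$. Consequently the function
\[
\Psi(x,y,\lambda)=\tilde W(\lambda x+(1-\lambda)y)-\lambda\tilde w(x)-(1-\lambda)\tilde w(y)-k\lambda(1-\lambda)|x-y|
\]
has an unconstrained local maximum at our triple. The first order conditions in $x$ and $y$ are
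\begin{equation}\label{eq:first}
\nabla\tilde w(x)=\nabla\tilde W(z)-(1-\lambda)ke,\qquad\nabla\tilde w(y)=\nabla\tilde W(z)+\lambda ke .
\end{equation}
In particular, $\xi_1=\nabla w(x)$ and $\xi_2=\nabla w(y)$ satisfy
\begin{equation}\label{eq:mean}
\lambda\xi_1+(1-\lambda)\xi_2=\xi,\qquad|\xi_1-\xi_2|=2m'd+k\le\ell .
\end{equation}

Write $\tilde X=D^2\tilde w(x)$, $\tilde Y=D^2\tilde w(y)$ and $\tilde Z=D^2\tilde W(z)$. For $\dot x,\dot y\in\Rn$ and $t\in\R$, let $\dot z=\lambda\dot x+(1-\lambda)\dot y+te$. The second derivative of $\Psi$ in the direction $(\dot x,\dot y,t/d)$ is
\begin{align*}
&\tilde Z\dot z\cdot\dot z-\lambda\tilde X\dot x\cdot\dot x-(1-\lambda)\tilde Y\dot y\cdot\dot y-\frac kd\lambda(1-\lambda)|(\dot x-\dot y)^\perp|^2+\frac{2kt^2}d\\
&\quad+\frac{2t}d\Big[\big(\nabla\tilde W(z)-\nabla\tilde w(x)\big)\cdot\dot x-\big(\nabla\tilde W(z)-\nabla\tilde w(y)\big)\cdot\dot y-k(1-2\lambda)e\cdot(\dot x-\dot y)\Big],
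\end{align*}
where $\perp$ denotes the component orthogonal to $e$. By \eqref{eq:first}, the bracket equals $ke\cdot(\lambda\dot x+(1-\lambda)\dot y)$. Therefore
\begin{equation}\label{eq:secondvar}
\tilde Z\dot z\cdot\dot z+\frac{2k}d\,t\,\dot z\cdot e\le\lambda\tilde X\dot x\cdot\dot x+(1-\lambda)\tilde Y\dot y\cdot\dot y+\frac kd|\dot x-\dot y|^2 .
\end{equation}

Let $S_i=S(\xi_i)$ and $\bar S=\lambda S_1+(1-\lambda)S_2\ge I$. Choose an orthonormal basis $f_1,\dots,f_n$ with $\bar Sf_n=t_*e$, where $t_*\ge1$. We apply \eqref{eq:secondvar} with the following $n+1$ choices of $(\dot x,\dot y,t)$:
\[
(S_1f_i,S_2f_i,0)\ \text{ for }i<n,\qquad(S_1f_n,S_2f_n,-t_*),\qquad(0,0,t_*).
\]
The corresponding vectors $\dot z$ are $\bar Sf_i$, $0$ and $\bar Sf_n$. Summing gives
\[
\tr(\bar S^2\tilde Z)+\frac{2k}d\le\lambda\tr(S_1^2\tilde X)+(1-\lambda)\tr(S_2^2\tilde Y)+\frac kd|S_1-S_2|^2 .
\]
We now use \eqref{eq:nondiv} and the identity $\lambda|S_1|^2+(1-\lambda)|S_2|^2-|\bar S|^2=\lambda(1-\lambda)|S_1-S_2|^2$ to get
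\begin{equation}\label{eq:traced}
\tr(\bar S^2Z)+\frac{2k}d\le\lambda b(\xi_1)+(1-\lambda)b(\xi_2)+\Big(\frac kd+m'\Big)|S_1-S_2|^2 .
\end{equation}
By \eqref{eq:symbols}, \eqref{eq:mean} and Taylor's formula,
\[
|S_1-S_2|^2+|\bar S^2-A(\xi)|+\frac{|\lambda b(\xi_1)+(1-\lambda)b(\xi_2)-b(\xi)|}{b(\xi)}\le C\frac{\gamma\ell^2}{\rho(\xi)^2}.
\]
If $c_1$ is small, then $|S_1-S_2|\le1$. Since $k/d\ge K\e$ and $m'\le1$, the claim follows from \eqref{eq:traced}.
\end{proof}

Next we show that the additive error $\e$ can be reduced by a large factor, at the cost of adding $C\e$ to $m$. We fix $\delta=2^{-10}$.

\begin{lem}\label{lem:key}
There are universal constants $K$, $c_*$ and $C$ such that the following holds. If $w$ is $(m,\e)$-convex in $B_1$ and
\begin{equation}\label{eq:small}
\tau\le\delta\e,\qquad\ell\le c_*\kappa,\qquad\gamma\ell^2\le\e\kappa,
\end{equation}
then $w$ is $(m+C\e,3\delta\e)$-convex in $B_{1/4}$.
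\end{lem}

\begin{proof}
Since $K\e|x-y|\le\delta^{-1}K^2\e|x-y|^2+\delta\e$, it suffices to prove that
\begin{equation}\label{eq:goal}
w-\bar w\le2\delta\e\qquad\text{in }\overline B_{1/4}.
\end{equation}
We will use a large constant $\Theta$ and a small constant $t_0\in(0,1)$. The constants are chosen in the order $\Theta$, $t_0$, $K$, $c_*$, with $c_*\le c_1$. Note that $\tau\le\e\le c_*\kappa\le c_*$.

\smallskip
\emph{Step 1: $w(z_0)=\bar w(z_0)$ if $z_0\in\overline B_{3/8}$ and $|\nabla w(z_0)|\ge t_0$.}
There is $r=r(t_0)\le\frac1{16}$ such that $|\nabla w-\nabla w(z_0)|\le t_0/2$ in $B_{4r}(z_0)$. Starting from a point of $B_{2r}(z_0)$ and moving a distance $2r$ in the direction $-\nabla w(z_0)$ lowers $w$ by at least $t_0r$. As $w\ge0$, we get $w\ge t_0r>\tau$ in $B_{2r}(z_0)$ if $c_*$ is small. So equality holds in \eqref{eq:nondiv} in this ball, and the Schauder estimates give $|D^2w|\le C(t_0)$ in $B_r(z_0)$.

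Suppose that $w(z_0)>\bar w(z_0)$, and let $W=w-2\e r^{-2}|\cdot-z_0|^2$. Then $W-\bar w$ attains a positive maximum over $\overline B_r(z_0)$ at an interior point $z$. The first and second derivatives of $W$ and $w$ at $z$ differ by at most $C(t_0)\e$. Comparing Lemma~\ref{lem:three} with the equation for $w$, we find that
\[
K\e\le C(t_0)(\e+\gamma\ell^2)\le2C(t_0)\e .
\]
This is impossible if $K$ is large.

\smallskip
\emph{Step 2: a sup-convolution.}
Define
\[
G(\xi)=\Theta\e\int_0^{|\xi|}t(t+\kappa)^{\gamma-1}\,dt,\qquad\omega(\xi)=\frac{\kappa+\gamma\rho(\xi)}{\rho(\xi)^2}.
\]
The function $G$ is $C^2$ and superlinear. The eigenvalues of $D^2G(\xi)$ are $\Theta\e(|\xi|+\kappa)^{\gamma-1}$ and $\Theta\e(|\xi|+\kappa)^{\gamma-2}(\kappa+\gamma|\xi|)$. Hence
\begin{equation}\label{eq:G}
D^2G(\xi)\ge H(\xi)I,\qquad\text{where }H(\xi):=c\,\Theta\e\,\omega(\xi)/b(\xi).
\end{equation}
The conjugate function $G^*$ is non-negative and $C^2$, with $G^*(0)=0$. If $\nabla G^*(\zeta)=\xi$, then $D^2G^*(\zeta)=D^2G(\xi)^{-1}$. For $|\xi|\le2t_0$ we have $G(\xi)\le C\Theta\e t_0$, and we choose $t_0$ so that this is at most $\delta\e$.

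Let $z\in\overline B_{3/8}$ with $|\nabla w(z)|\le t_0$, and let $z'$ maximize $w(z')-G^*(z'-z)$ over $\overline B_1$. Then $w(z')\ge w(z)$. If $C_0$ is a universal Lipschitz constant for $w$, Young's inequality gives
\[
(C_0+1)|z'-z|-C\Theta\e\le G^*(z'-z)\le C_0|z'-z| ,
\]
so $|z'-z|\le C\Theta\e$. If $c_*$ is small, it follows that $z'\in B_{1/2}$ and that $|\nabla w|\le2t_0$ on the segment $[z,z']$. By Young's inequality again,
\begin{equation}\label{eq:supconv}
w(z')-G^*(z'-z)\le w(z)+2t_0|z'-z|-G^*(z'-z)\le w(z)+\delta\e .
\end{equation}

\smallskip
\emph{Step 3: points with small gradient.}
Suppose that \eqref{eq:goal} fails at $z_0\in\overline B_{1/4}$. By Step~1, $z_0$ belongs to the open set $V=B_{1/8}(z_0)\cap\{|\nabla w|<t_0\}$. Let $\psi(z)=64\e|z-z_0|^2$, and let $(z,z')$ maximize
\[
w(z')-G^*(z'-z)-\bar w(z)-\psi(z)
\]
over $\overline V\times\overline B_1$. The maximum exceeds $2\delta\e$, so \eqref{eq:supconv} gives
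\[
w(z)-\bar w(z)>\psi(z)+\delta\e .
\]
On $\partial V$ we have either $\psi=\e$ or, by Step~1, $w=\bar w$. Hence $z\in V$. Moreover $w(z')\ge w(z)>\delta\e\ge\tau$. Thus $\xi_0=\nabla w(z')$ and $N=D^2w(z')$ satisfy
\begin{equation}\label{eq:N}
\tr(A(\xi_0)N)=b(\xi_0),\qquad\text{and so}\qquad|N|\ge c\,b(\xi_0)\ge c' ,
\end{equation}
with a universal $c'>0$. Since $z'$ is an interior maximum point, we also have $\nabla G^*(z'-z)=\xi_0$.

Let $s=\frac12\min\{H(\xi_0),1/|N|\}$. For small $\zeta\in\Rn$ we define
\[
W(z+\zeta)=w(z'+\zeta+sN\zeta)-G^*(z'-z+sN\zeta)-\psi(z+\zeta).
\]
Then $W-\bar w$ has a local maximum at $z$. Its gradient there is governed by $\nabla W(z)=\xi:=\xi_0-\nabla\psi(z)$, and $|\xi-\xi_0|\le16\e\le\kappa$. By \eqref{eq:G} and the choice of $s$,
\[
D^2W(z)\ge N+2sN^2+s^2N^3-\frac{s^2}{H(\xi_0)}N^2-128\e I\ge Z:=N+sN^2-128\e I .
\]
After subtracting a non-negative quadratic form in $\zeta$ from $W$, we may assume that $D^2W(z)=Z$. By \eqref{eq:N} we have $|Z|+b(\xi)+1\le C|N|$. Therefore Lemma~\ref{lem:three}, \eqref{eq:symbols} and \eqref{eq:small} give
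\begin{align*}
\tr(A(\xi_0)Z)&\le b(\xi_0)-K\e+C\Big(\frac{\gamma\ell^2}{\rho(\xi_0)^2}+\frac{\gamma\e}{\rho(\xi_0)}\Big)|N|\\
&\le b(\xi_0)-K\e+C\e\,\omega(\xi_0)|N| .
\end{align*}
On the other hand, $\tr(A(\xi_0)Z)\ge b(\xi_0)+s|N|^2-C\e$, since $A\ge I$. If $K$ is large, we conclude that $s|N|\le C\e\,\omega(\xi_0)$. By \eqref{eq:G} and \eqref{eq:N}, this implies
\[
\min\{c\,\Theta\e\,\omega(\xi_0),\,1\}\le C\e\,\omega(\xi_0),
\]
where $c$ and $C$ do not depend on $\Theta$, $t_0$, $K$ or $c_*$. But $\e\,\omega(\xi_0)\le C\e/\kappa\le Cc_*$. We reach a contradiction if $\Theta$ is large and $c_*$ is small.
\end{proof}

\subsection{Iteration}
We now return to $u$. It is essential that $C_1$ below is independent of $\eta$, and that $m_*$ is independent of $\gamma$.

\begin{prop}\label{prop:step}
There is a universal $C_1\ge1$, and for each $\eta\in(0,1)$ there is $m_*=m_*(n,\bar p,\eta)>0$, such that the following holds. If $u$ is $(m,\e)$-convex in $B_1$ and
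\[
0<\eta\gamma m\le\e\le m\le m_*,
\]
then $u$ is $(m+C_1\e,\e/128)$-convex in $B_{1/4}$.
\end{prop}

\begin{proof}
Let $w$ solve \eqref{eq:w} with $\kappa=\Lambda m$, where $\Lambda\ge1$. We apply Lemma~\ref{lem:key} with $2\e$ in place of $\e$. Then $\ell\le Cm$ and $\gamma\ell^2\le C\eta^{-1}\e m$, so the last two conditions in \eqref{eq:small} hold if $\Lambda=\Lambda(n,\bar p,\eta)$ is large. We choose $m_*$ so small that $\kappa\le1$ and that, by Lemma~\ref{lem:reg},
\[
\tau+\sup_{B_2}|u-w|\le C\gamma(\Lambda m)^{1+\frac1{2n}}\le C\Lambda^2\eta^{-1}m_*^{\frac1{2n}}\,\e\le\delta\e .
\]
Then $w$ is $(m,2\e)$-convex in $B_1$, and hence $(m+C_1\e,6\delta\e)$-convex in $B_{1/4}$. It follows that $u$ is $(m+C_1\e,8\delta\e)$-convex in $B_{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $\vartheta=4^{p'-2}\in[\frac14,1)$. Since $2-p'\ge\gamma/(\bar p-1)$, there is a universal $\eta\in(0,1)$ such that
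\[
\eta\gamma\le1\qquad\text{and}\qquad1+2C_1\eta\gamma\le2^{2-p'}=\vartheta^{-1/2}.
\]
Take $m_*$ from Proposition~\ref{prop:step} and set $\e_0=m_*/(1+2C_1)$. We may assume that $\D(u)>0$. Define $m_0=d_0=\D(u)$ and
\[
m_{j+1}=\vartheta(m_j+C_1d_j),\qquad d_{j+1}=\max\{d_j/8,\ \eta\gamma m_{j+1}\}.
\]
By induction, $\eta\gamma m_j\le d_j\le m_j$. The numbers $M_j=m_j+2C_1d_j$ satisfy
\[
M_{j+1}\le(1+2C_1\eta\gamma)m_{j+1}+\tfrac14C_1d_j\le(1+2C_1\eta\gamma)\vartheta M_j\le\vartheta^{1/2}M_j .
\]
In particular $m_j\le M_0\le m_*$ for all $j$.

If a function $v$ is $(m,\e)$-convex in $B_{1/4}$, then $4^{p'}v(\cdot/4)$ is $(\vartheta m,16\e)$-convex in $B_1$. So Proposition~\ref{prop:step} and induction show that $u_{4^{-j}}$ is $(m_j,d_j)$-convex in $B_1$. Hence
\[
\D(u_{4^{-j}})\le m_j+d_j\le M_j\le C\,(4^{-j})^{(2-p')/2}\,\D(u).
\]
For $4^{-j-1}\le r\le4^{-j}$ we have $\D(u_r)\le16\,\D(u_{4^{-j}})$, which completes the proof.
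\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $\e_0$ be the constant of Theorem~\ref{thm:decay} for $\bar p=3$. We claim that there is $p_n\in(2,3]$ such that $\D(U)\le\e_0$ for every global $p$-solution $U$ with $U(0)=0$ and $2\le p\le p_n$. Otherwise there would be counterexamples with exponents tending to $2$. By Lemma~\ref{lem:basic}, a subsequence would converge to a global $2$-solution $U$ with at most quadratic growth and $\D(U)\ge\e_0$. But such solutions are convex \cite{Caf98}.

Now let $2<p\le p_n$ and let $U$ be a global $p$-solution, translated so that $U(0)=0$. Then $\D(U_R)\le\e_0$ for every $R>0$. Theorem~\ref{thm:decay} gives $\D(U_r)\le C(r/R)^{(2-p')/2}$ for $r\le R$. Letting $R\to\infty$, we see that $U$ is convex in $B_r$ for every $r$.
\end{proof}

\section{Regularity of the free boundary}

From now on, $u$ is a solution to the $(\phi,f)$-obstacle problem and \eqref{eq:P} holds. We fix $\Omega'\Subset\Omega$. In statements about $u$, constants may also depend on $\Omega'$, on the data in \eqref{eq:P}, and on the local $C^{1,\beta}$-norm of $u$.

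\subsection{Comparison estimates}
For $x_1\in\Omega$ and $p=p(x_1)$ we define
\[
u_{x_1,r}(x)=\Big(\frac{a(x_1)}{f(x_1)}\Big)^{\frac1{p-1}}\,\frac{u(x_1+rx)}{r^{p'}} .
\]

\begin{lem}\label{lem:approx}
There are $r_0,\beta_1\in(0,1)$ such that the following hold for $x_1\in\Omega'$ and $r\le r_0$.
\begin{enumerate}
\item Suppose that $u_{x_1,r}(0)\le1$, and let $\hat u$ be the $p(x_1)$-solution in $B_4$ with boundary values $u_{x_1,r}$. Then $\hat u\le C$ in $B_4$, and $|u_{x_1,r}-\hat u|\le r^{\beta_1}$ in $B_3$.
\item If $x\in B_2\cap\overline{\{u_{x_1,r}>0\}}$ and $0<s\le1$, then $\sup_{B_s(x)}u_{x_1,r}\ge cs^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $p=p(x_1)$ and $\tilde u=u_{x_1,r}$. Since $u\ge0$ and $u(x_1)\le Cr^{p'}$, H\"older continuity of $\nabla u$ gives $|\nabla u|\le C(r^{p'-1}+r^\beta)$ in $B_{8r}(x_1)$. Let $y$ be a point of this ball and $t=|\nabla u(y)|$. If $t\ge r^2$, then by \eqref{eq:P},
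\[
\phi'(y,t)=a(x_1)t^{p-1}\big(1+O(r^\beta\log\tfrac1r+t^\beta)\big).
\]
If $t<r^2$, then both $\phi'(y,t)$ and $a(x_1)t^{p-1}$ are $O(r^2)$. With $y=x_1+rx$, set $J(x)=\partial\phi(y,\nabla u(y))/(rf(x_1))$ and $\tilde f(x)=f(y)/f(x_1)$. It follows that, for some $\beta_2>0$ and small $r$,
\[
\big|J-|\nabla\tilde u|^{p-2}\nabla\tilde u\big|\le r^{\beta_2}(1+|\nabla\tilde u|^{p-1}),\qquad|\tilde f-1|\le r^{\beta_2}\qquad\text{in }B_8 .
\]
By \eqref{eq:LS}, $0\le\Div J\le2$. So $\tilde u$ solves an equation of $p$-Laplace type with bounded data, and \cite{Tru67} bounds it in a H\"older space on $\overline B_4$ and in $W^{1,p}(B_4)$. By Lemma~\ref{lem:basic}~(2), $\hat u\le\sup_{B_4}\tilde u\le C$. Testing the two variational inequalities with $\pm(\hat u-\tilde u)$, we obtain
\[
\int_{B_4}\big(J-|\nabla\hat u|^{p-2}\nabla\hat u\big)\cdot\nabla(\tilde u-\hat u)\,dx\le\int_{B_4}(1-\tilde f)(\tilde u-\hat u)\,dx .
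\]
Since $p\ge2$, monotonicity and the Poincar\'e inequality give $\|\tilde u-\hat u\|_{W^{1,p}(B_4)}^{p-1}\le Cr^{\beta_2}$. Both functions are uniformly H\"older continuous in $B_{7/2}$, so the claim follows by interpolation.

(2) Suppose that $\sup_{B_4}u_{x_1,r}\le c_0$ with a small universal $c_0$. Then $\hat u\le c_0$, so $\hat u=0$ in $B_2$ by Lemma~\ref{lem:basic}~(3). By (1), $\sup_{B_4}u_{x_1,r/2}\le4r^{\beta_1}\le c_0$ if $r_0$ is small. Iterating, we find that $u(x_1)=0$. We apply this in a slightly larger subdomain. It shows that $\sup_{B_t(x_2)}u\ge ct^{p(x_2)'}$ for small $t$ whenever $u(x_2)>0$, and by continuity whenever $x_2\in\overline{\{u>0\}}$. Now take $x_2=x_1+rx$ and $t=sr$, and note that $s^{p(x_2)'}\ge s^2$ and $r^{p(x_2)'}\ge cr^{p(x_1)'}$.
\end{proof}

Let $x_j\in\Gamma\cap\Omega'$ and $r_j\to0$. We apply Lemma~\ref{lem:approx} with the radii $Rr_j$ for each fixed $R$, together with Lemma~\ref{lem:basic}. This shows that a subsequence of $u_{x_j,r_j}$ converges locally uniformly to a global $p$-solution $U$, where $p=\lim p(x_j)$, and that $0\in\partial\{U>0\}$. If $x_j=x_0$ for all $j$, we call $U$ a \emph{blow-up} of $u$ at $x_0$. By a diagonal argument, a blow-up of $U$ at $0$ is again a blow-up of $u$ at $x_0$.

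\subsection{Flat points}
For a function $U\ge0$, put $v=(p'U)^{1/p'}$. Where $U>0$ we have $|\nabla U|^{p-2}\nabla U=v|\nabla v|^{p-2}\nabla v$, and so
\begin{equation}\label{eq:v}
\Delta_pU=v\Delta_pv+|\nabla v|^p .
\end{equation}
Let $l$ be an affine function with $|\nabla l|=1$. We say that $U$ is \emph{$\e$-flat in $B$ with respect to $l$} if $(l-\e)_+\le v\le(l+\e)_+$ in $B$. The next lemma adapts the method of \cite{DeSS21}; compare also \cite{And16}.

\begin{lem}\label{lem:flat}
There are universal $\theta\in(0,\frac1{16})$ and $\e_1>0$ with the following property. If a $p$-solution is $\e$-flat in $B_1$ with respect to $x_n$ and $0<\e\le\e_1$, then it is $\frac{\theta\e}{16}$-flat in $B_{4\theta}$ with respect to some $l$.
\end{lem}

\begin{proof}
Let $U_j$ be $p_j$-solutions that are $\e_j$-flat in $B_1$ with respect to $x_n$, where $\e_j\to0$ and $p_j\to p$. It suffices to prove the conclusion along a subsequence, with a universal $\theta$. We write $x=(x',x_n)$ and $B_r^+=B_r\cap\{x_n>0\}$.

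By Lemma~\ref{lem:basic} and the Schauder estimates, $v_j\to x_n$ smoothly on compact subsets of $B_1^+$. Both $v_j$ and $x_n$ solve $v\Delta_{p_j}v+|\nabla v|^{p_j}=1$. Hence, along a subsequence, $(v_j-x_n)/\e_j$ converges locally uniformly in $B_1^+$ to a solution $g$, with $|g|\le1$, of the linearized equation
\[
\Delta_{x'}g+(p-1)\partial_{nn}g+\frac p{x_n}\partial_ng=0 .
\]

The function $x_n^{1-p'}$ solves this equation and blows up on $\{x_n=0\}$. So bounded solutions obey the maximum principle with no condition on this hyperplane. For $y\in B_{3/4}^+$ and $i<n$, compare the odd part of $g$ with respect to $\{x_i=y_i\}$ with a multiple of
\[
|x'-y'|^2+(x_n-y_n)_+^2+C(x_i-y_i)\big(\tfrac18-(x_i-y_i)\big)
\]
in the set $\{|x'-y'|<\frac18,\ x_i>y_i,\ 0<x_n<y_n+\frac18\}$. This bounds $\partial_ig(y)$. Since $\partial_ig$ solves the same equation, repeating the argument bounds $D^2_{x'}g$ in $B_{1/2}^+$. Then $|\partial_n(x_n^{p'}\partial_ng)|\le Cx_n^{p'}$. As $g$ is bounded and $p'>1$, the limit of $x_n^{p'}\partial_ng$ at $x_n=0$ is zero, and so $|\partial_ng|\le Cx_n$. Hence there is an affine function $l_0(x')$ with universally bounded coefficients such that $|g-l_0|\le C_2|x|^2$ in $B_{1/2}^+$.

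Let $r=4\theta$. In the cylinder $T=\{|x'|<\frac14,\ |x_n|<r\}$ we define
\[
Q=C_3\big(|x'|^2-nx_n^2+(n+2)r^2\big)-r^2x_n,\qquad V^\pm=x_n+\e_j(l_0\pm Q),
\]
where $C_3>C_2$ is universal and $C_3\ge16(1+\sup_T|l_0|)$. Note that $Q\ge C_3(|x'|^2+r^2)$ in $\overline T$. For large $j$ we have
\begin{equation}\label{eq:trap}
(V^-)_+\le v_j\le(V^+)_+
\end{equation}
on $\partial T$. Indeed, this follows on the top from the convergence to $g$, and on the side from flatness. On the bottom all three functions vanish.

In $\{V^\pm>0\}$ we have $x_n\ge-C\e_j$, and
\[
V^\pm\Delta_{p_j}V^\pm+|\nabla V^\pm|^{p_j}-1=\mp\e_j\Big[2C_3\big(2n(p_j-1)+1\big)x_n+p_jr^2\Big]+O(\e_j^2).
\]
For large $j$ the bracket is at least $r^2$. By \eqref{eq:v}, the $C^1$-functions $(V^\pm)_+^{p_j'}/p_j'$ can be compared with $U_j$ by Lemma~\ref{lem:basic}~(2). So \eqref{eq:trap} holds in $T$. In $B_r$ we have $Q\le C\theta^2$, and the gradient of $x_n+\e_jl_0$ has length $1+O(\e_j^2)$. It remains to choose $\theta$ with $C\theta^2\le\theta/32$.
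\end{proof}

\begin{prop}\label{prop:regular}
If some blow-up of $u$ at $x_0\in\Gamma$ is a half-space solution, then $x_0$ is regular.
\end{prop}

\begin{proof}
We first note that flatness passes between nearby functions. Suppose that $U_1,U_2\ge0$, that $|U_1-U_2|\le\mu$ in $B_3$, and that $U_2$ satisfies the lower bound of Lemma~\ref{lem:approx}~(2), as every $p$-solution in $B_3$ does. Let $s=C\sqrt\mu\le1$ with $C$ large, and let $R\le2$. If $U_1$ is $\e$-flat in $B_{R+s}$ with respect to $l$, then $U_2$ is $(\e+2s)$-flat in $B_R$ with respect to $l$. Indeed, $|v_1-v_2|\le s$. Moreover, if $x\in B_R$ and $l(x)+\e\le-s$, then $U_2\le\mu<cs^2$ in $B_s(x)$, which forces $U_2(x)=0$.

We may assume that $x_0\in\Omega'$. Let $x_1\in\Gamma\cap\Omega'$ and $r\le r_0$. Suppose that $u_{x_1,r}$ is $\e$-flat in $B_2$ with respect to a linear function, and that
\begin{equation}\label{eq:flatcond}
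\e\le\e_1/2,\qquad Cr^{\beta_1/2}\le\theta\e/16 .
\end{equation}
Then the function $\hat u$ of Lemma~\ref{lem:approx} is $2\e$-flat in $B_1$. By Lemma~\ref{lem:flat} it is $\frac{\theta\e}8$-flat in $B_{4\theta}$ with respect to some $l$. Hence $u_{x_1,r}$ is $\frac{\theta\e}4$-flat in $B_{2\theta}$ with respect to $l$. Since $x_1\in\Gamma$, we have $|l(0)|\le\frac{\theta\e}4$. Thus $u_{x_1,\theta r}$ is $\frac\e2$-flat in $B_2$ with respect to a linear function.

Choose $\alpha\in(0,\beta_1/2]$ with $\theta^\alpha\ge\frac12$, and fix a small $\e>0$. Let $U^\nu$ be the given blow-up. By the first paragraph, there is $r$ satisfying \eqref{eq:flatcond} such that $u_{x_1,r}$ is $\e$-flat in $B_2$ with respect to $x\cdot\nu$ for all $x_1\in\Gamma$ near $x_0$. By induction, $u_{x_1,\theta^jr}$ is $\theta^{\alpha j}\e$-flat in $B_2$ with respect to some $x\cdot\nu_j(x_1)$. Comparing consecutive scales, we get $|\nu_{j+1}-\nu_j|\le C\theta^{\alpha j}\e$. So $\nu_j(x_1)$ converges to a unit vector $\nu(x_1)$ with $|\nu(x_1)-\nu|\le C\e$, and for $x\in B_r(x_1)$,
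\begin{align*}
u(x)>0&\quad\text{if }(x-x_1)\cdot\nu(x_1)>C\e r^{-\alpha}|x-x_1|^{1+\alpha},\\
u(x)=0&\quad\text{if }(x-x_1)\cdot\nu(x_1)<-C\e r^{-\alpha}|x-x_1|^{1+\alpha}.
\end{align*}
This holds for all $x_1\in\Gamma$ near $x_0$. Therefore, near $x_0$, the set $\{u>0\}$ is the region above a Lipschitz graph in the direction $\nu$. The graph has a uniform expansion of order $1+\alpha$ at each point, so it is $C^{1,\alpha}$.
\end{proof}

\subsection{Convex blow-ups}
We do not know that blow-ups are homogeneous. To exclude convex cones as contact sets, we use instead a sharp gradient bound of Modica type \cite{Mod85}.

\begin{prop}\label{prop:cone}
Let $U_0$ be a convex global $p$-solution with $0\in\partial\{U_0>0\}$. If $\{U_0=0\}$ has an interior point, then every blow-up $U$ of $U_0$ at $0$ is a half-space solution.
\end{prop}

\begin{proof}
The function $U$ is convex and vanishes on the closed tangent cone $\mathcal C\ne\Rn$ of $\{U_0=0\}$ at $0$. By Lemma~\ref{lem:basic}~(3), every interior point of $\{U=0\}$ belongs to $\mathcal C$. Hence $\{U=0\}=\mathcal C$.

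In $\{U>0\}$ we have $\nabla U\ne0$ by convexity. With $e=\nabla U/|\nabla U|$, the equation and convexity give $(p-1)|\nabla U|^{p-2}D^2Ue\cdot e\le1$. Consider a solution of $\dot x=-\nabla U/|\nabla U|^2$. Along it, $U$ decreases at unit rate, and $|\nabla U|^p$ decreases at rate at most $p'$. Also $|x|$ is non-increasing, so the curve stays bounded and $\nabla U\to0$ as $U\to0$. It follows that $|\nabla U|^p\le p'U$. Thus $(p'U)^{1/p'}$ is $1$-Lipschitz, and
\begin{equation}\label{eq:upper}
U(x)\le|x|^{p'}/p' .
\end{equation}

Choose $x_1\in\partial\mathcal C$ at which $\mathcal C$ has a unique outer unit normal $\nu$. Since $U$ is convex and $U(tx_1)=0$ for $t\ge0$, the functions $U(\cdot+tx_1)$ are non-increasing in $t$. As $t\to\infty$ they converge to a convex global $p$-solution that has $0$ as a free boundary point and vanishes on
\[
\overline{\textstyle\bigcup_{t>0}(\mathcal C-tx_1)}=\{x\cdot\nu\le0\}.
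\]
A convex function that vanishes on $\{x\cdot\nu=0\}$ depends only on $x\cdot\nu$. So the limit is $U^\nu$, and $U\ge U^\nu$.

By \eqref{eq:upper}, equality holds at $x=\nu$. Near any point of $\{x\cdot\nu>0\}$ where $U=U^\nu$, the difference $U-U^\nu$ solves a linear uniformly elliptic equation. The strong maximum principle gives $U=U^\nu$ in $\{x\cdot\nu\ge0\}$. Then $U$ too depends only on $x\cdot\nu$. Since $\mathcal C$ is a cone with interior points, $U=U^\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fb}]
Let $\e_0$ be the constant of Theorem~\ref{thm:decay}. We use Theorem~\ref{thm:convex} for $p\le p_n$ and Theorem~\ref{thm:decay} for $p>p_n$. They give a universal $\theta_0\in(0,1)$ such that every global $p$-solution $U$ with $U(0)=0$ satisfies
\begin{equation}\label{eq:half}
\D(U)\le\e_0\quad\Longrightarrow\quad\D(U_{\theta_0})\le\tfrac12\D(U).
\end{equation}
In particular, $U$ is convex if $\D(U_R)\le\e_0$ for a sequence $R\to\infty$. By \eqref{eq:half} and the compactness noted after Lemma~\ref{lem:approx}, there is $r_1>0$ such that, for $x\in\Gamma\cap\Omega'$ and $r\le r_1$,
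\[
\D(u_{x,r})\le\e_0\quad\Longrightarrow\quad\D(u_{x,\theta_0r})\le\e_0 .
\]
So if $\D(u_{x,r})\le\e_0$ for one $r\le r_1$, then the same holds at all the scales $\theta_0^jr$, and every blow-up at $x$ is convex.

Let $\Sigma$ be the set of points of $\Gamma$ at which some blow-up is not convex. We have shown that
\begin{equation}\label{eq:Sigma}
\Sigma\cap\Omega'=\big\{x\in\Gamma\cap\Omega' : \D(u_{x,r})\ge\e_0\text{ for all }r\le r_1\big\}.
\end{equation}
Since $x\mapsto\D(u_{x,r})$ is continuous and $\Omega'$ is arbitrary, $\Sigma$ is relatively closed. Part (i) follows from Theorem~\ref{thm:convex}.

Let $x_0\in\Gamma\setminus\Sigma$. If the contact set of some blow-up at $x_0$ has an interior point, then $x_0$ is regular by Propositions~\ref{prop:cone} and~\ref{prop:regular}. Otherwise the contact set of every blow-up is a convex set without interior points, so it lies in a hyperplane through $0$. Limits of zeros of $u_{x_0,r_j}$ are zeros of the corresponding blow-up. Hence $x_0$ is thin.

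It remains to prove (ii). Let $\mathcal G$ be the compact family of all pairs $(p,U)$, where $p\in[2,\bar p]$ and $U$ is a global $p$-solution with $U(0)=0$. For such a pair, consider the compact set
\[
\Sigma(U)=\big\{x\in\overline B_1 : U(x)=0\text{ and }\D(U_{x,r})\ge\e_0\text{ for all }r>0\big\}.
\]
We claim that $\mathcal H^{n-1}(\Sigma(U))=0$. By Lemma~\ref{lem:second}, the function $F=|\nabla U|^{p-1}|D\nu|^2\chi_{\{\nabla U\ne0\}}$ is integrable in $B_2$, where $\nu=\nabla U/|\nabla U|$. Hence $r^{1-n}\int_{B_r(x)}F\to0$ as $r\to0$ for $\mathcal H^{n-1}$-almost every $x\in\overline B_1$, see \cite[Section~2.4.3]{EvaG92}. Let $x$ be such a point with $U(x)=0$, and let $\tilde U$ be a limit of $U_{x,r}$ as $r\to0$. The above quantity is scale invariant, and the convergence is smooth where $\nabla\tilde U\neq0$. Therefore the direction $\nu$ of $\nabla\tilde U$ is constant on each component of $\{\nabla\tilde U\ne0\}$.

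On such a component the equation gives $|\nabla\tilde U(y)|^{p-1}=y\cdot\nu-t$ for a constant $t$, so the component is the half-space $\{y\cdot\nu>t\}$. There are at most two disjoint half-spaces, and $\tilde U$ vanishes on the convex set that remains. Thus $\tilde U$ is a sum of at most two translated half-space solutions. It is convex, so $x\notin\Sigma(U)$. This proves the claim.

We conclude with Federer's covering argument. Each $\Sigma(U)$ is covered by a finite family of open balls whose radii $t_i$ satisfy $\sum_i(2t_i)^{n-1}<\frac12$. The sets $\Sigma(U)$ are upper semicontinuous on $\mathcal G$. So there is a finite list of such families with the property that each $\Sigma(U)$ is covered by one of them. Fix a universal $s_0\in(0,n-1)$ such that $\sum_i(2t_i)^{s_0}\le\frac12$ for each family in the list.

Suppose that $x_j\in\Sigma\cap\Omega'$, $r_j\to0$ and $u_{x_j,r_j}\to U$. If $y_j\in\Sigma$ and $(y_j-x_j)/r_j\to y\in\overline B_1$, then $u_{y_j,rr_j}\to U_{y,r}$ for every $r>0$, by the H\"older continuity of $p$, $a$ and $f$. So $y\in\Sigma(U)$, by \eqref{eq:Sigma} in a slightly larger subdomain. It follows that, for all small $r$ and all $x\in\Sigma\cap\Omega'$, the set $\overline B_1\cap(\Sigma-x)/r$ is covered by a family from the list. Hence $\Sigma\cap\overline B_r(x)$ is covered by balls centred on $\Sigma$ whose radii $r_i$ satisfy $\sum_ir_i^{s_0}\le\frac12r^{s_0}$. Starting from a sufficiently small ball in $\Omega'$ and iterating, we obtain $\mathcal H^{s_0}(\Sigma\cap\Omega')=0$. This proves (ii).
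\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL97} O.~Alvarez, J.-M.~Lasry and P.-L.~Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.

\bibitem{And16} J.~Andersson, \emph{Almost everywhere regularity for the free boundary of the normalized $p$-harmonic obstacle problem $p>2$}, arXiv:1611.04397.

\bibitem{Caf77} L.~Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977), 155--184.

\bibitem{Caf98} L.~Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CRS17} L.~Caffarelli, X.~Ros-Oton and J.~Serra, \emph{Obstacle problems for integro-differential operators: regularity of solutions and free boundaries}, Invent. Math. 208 (2017), 1155--1211.

\bibitem{ChaL11} S.~Challal and A.~Lyaghfouri, \emph{On the porosity of the free boundary in the $p(x)$-obstacle problem}, Port. Math. 68 (2011), 109--123.

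\bibitem{ChaLR12} S.~Challal, A.~Lyaghfouri and J.~F.~Rodrigues, \emph{On the $A$-obstacle problem and the Hausdorff measure of its free boundary}, Ann. Mat. Pura Appl. 191 (2012), 113--165.

\bibitem{DamS04} L.~Damascelli and B.~Sciunzi, \emph{Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations}, J. Differential Equations 206 (2004), 483--515.

\bibitem{DeSS21} D.~De Silva and O.~Savin, \emph{On certain degenerate one-phase free boundary problems}, SIAM J. Math. Anal. 53 (2021), 649--680.

\bibitem{EvaG92} L.~C.~Evans and R.~F.~Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{Fan07} X.~Fan, \emph{Global $C^{1,\alpha}$ regularity for variable exponent elliptic equations in divergence form}, J. Differential Equations 235 (2007), 397--417.

\bibitem{FKR17} A.~Figalli, B.~Krummel and X.~Ros-Oton, \emph{On the regularity of the free boundary in the $p$-Laplacian obstacle problem}, J. Differential Equations 263 (2017), 1931--1945.

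\bibitem{HasO22} P.~H\"ast\"o and J.~Ok, \emph{Maximal regularity for local minimizers of non-autonomous functionals}, J. Eur. Math. Soc. 24 (2022), 1285--1334.

\bibitem{IshL90} H.~Ishii and P.-L.~Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\bibitem{KKPS00} L.~Karp, T.~Kilpel\"ainen, A.~Petrosyan and H.~Shahgholian, \emph{On the porosity of free boundaries in degenerate variational inequalities}, J. Differential Equations 164 (2000), 110--117.

\bibitem{KarL20} A.~Karppinen and M.~Lee, \emph{H\"older continuity of the minimizer of an obstacle problem with generalized Orlicz growth}, arXiv preprint, June 2020.

\bibitem{Kor83} N.~Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem{LeeS03} K.~Lee and H.~Shahgholian, \emph{Hausdorff measure and stability for the $p$-obstacle problem $(2<p<\infty)$}, J. Differential Equations 195 (2003), 14--24.

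\bibitem{Lie91} G.~M.~Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. Partial Differential Equations 16 (1991), 311--361.

\bibitem{Mod85} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{SavY25} O.~Savin and H.~Yu, \emph{Stable and minimizing cones in the Alt--Phillips problem}, arXiv:2502.18192.

\bibitem{Tru67} N.~S.~Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. 20 (1967), 721--747.

\bibitem{YuZ26} J.~Yu and J.~Zheng, \emph{Hausdorff measure of the free boundary for the $p$-obstacle problem with subcritical exponents}, arXiv:2603.23121.

\end{thebibliography}

\end{document}
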